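# Unitary Flat Connections and SL(2,ℂ) Knot Homologies

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every connected component of the space of unitary flat connections contributes an independent class to sheaf-theoretic $SL(2,\mathbb C)$ Floer homology, however singular the component is. It follows that the knot homology of Côté and Manolescu detects the unknot, which answers a question of theirs. We also turn the relation with the knot signature, found by Gukov for $(2,k)$ torus knots, into an inequality and a congruence valid for all knots. For closed manifolds, the homology detects $S^3$ among homology spheres and its framed version never vanishes. Together with a recent theorem of Gunningham and Safronov, this shows that the generic Kauffman bracket skein module of every closed oriented 3-manifold is nonzero.

## 1. Introduction

Gauge theory suggests that a count of flat connections should be the Euler characteristic of a homology theory. For $SL(2,\mathbb C)$ connections on a knot complement with fixed meridian holonomy, such a theory was proposed by Gukov [1], using surface operators in twisted $\mathcal N=4$ Yang–Mills theory. For the torus knot $T_{2,k}$ he found reduced homology of dimension $2(k-1)$, with four states for each irreducible connection. He suggested that the resulting relation with the signature holds for some class of knots. With one state per connection, it reads
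$$\chi=\tfrac12|\sigma(K)|. \tag{1.1}$$

A mathematical model for homologies of this kind replaces open strings between two branes by the cohomology of a perverse sheaf on their intersection. In this way Abouzaid and Manolescu [2] defined groups $HP^*(Y)$ and $HP^*_\#(Y)$ for a closed connected oriented 3-manifold $Y$. Côté and Manolescu [3] then defined groups $HP^*_\tau(K)$ for a knot, where $\tau\in(-2,2)$. These are the theories we study.

| Homology | Support $X$ of the sheaf | Unitary part $Z\subset X$ |
|---|---|---|
| $HP_\tau(K)$ | irreducible characters with meridian trace $\tau$ | $Z_\tau(K)$ |
| $HP(Y)$ | irreducible characters of $\pi_1Y$ | $Z(Y)$ |
| $HP_\#(Y)$ | $\mathrm{Hom}(\pi_1Y,SL(2,\mathbb C))$ | $\mathrm{Hom}(\pi_1Y,SU(2))$ |

**Table 1:** *The three theories and their spaces of flat connections.*

The knot homology has been computed, for generic $\tau$, for two-bridge knots, torus knots, certain pretzel knots and some connected sums [3]. Its Euler characteristic is generically constant in $\tau$ and additive [4]. The figure-eight knot has $HP^*_\tau=\mathbb Z^2$ in degree zero, so (1.1) fails in general.

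For an arbitrary knot we know of no previous lower bound. Indeed, the introduction of [3] ends by asking whether a knot with $HP^*_\tau(K)=0$ for all $\tau$ must be trivial. The existence of flat connections does not settle this, because a nonzero perverse sheaf can have zero cohomology. The vanishing cycles of $t(x^2+y^3)$ on $\mathbb C^*\times\mathbb C^2$ are an example.

We write $\mathbb F=\mathbb Z/2$, and $b_0$ for the number of connected components. *Let $K\subset S^3$ be any knot, and let $\tau=2\cos\alpha$, where $0<\alpha<\pi$ and $\Delta_K(e^{2i\alpha})\ne0$. We prove that*
$$\operatorname{rank}HP^0_\tau(K)\ \ge\ b_0(Z_\tau(K)), \tag{1.2}$$
$$\dim HP^*_\tau(K;\mathbb F)\ \ge\ \tfrac12|\sigma_K(e^{2i\alpha})|. \tag{1.3}$$
Here $\Delta_K$ is the Alexander polynomial and $\sigma_K$ is the equivariant signature. *The value $\tau=0$ is always allowed, and there we also have*
$$\dim HP^*_0(K;\mathbb F)\ge\tfrac12(\det K-1),\qquad \chi(HP^*_0(K))\equiv\tfrac12\sigma(K)\pmod 2, \tag{1.4}$$
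$$HP^0_0(K)=0\iff K\text{ is the unknot}. \tag{1.5}$$
Thus the question of [3] has a positive answer, and a single trace and a single degree suffice.

The same arguments apply to closed manifolds. *For every $Y$,*
$$\operatorname{rank}HP^0_\#(Y)\ \ge\ b_0\big(\mathrm{Hom}(\pi_1Y,SU(2))\big)\ \ge\ 1. \tag{1.6}$$
*If $Y$ is an integral homology sphere with Casson invariant $\lambda(Y)$, then*
$$\dim HP^*(Y;\mathbb F)\ge2|\lambda(Y)|,\qquad HP^0(Y)=0\iff Y\cong S^3. \tag{1.7}$$

A recent preprint of Gunningham and Safronov [5] relates $HP^0_\#$ to the Kauffman bracket skein module $\mathcal S(Y)$ over $\mathbb Q(A)$. Combined with it, (1.6) proves the conjecture of Detcherry, Kalfagianni and Sikora that $\mathcal S(Y)\neq0$ for all $Y$ [6, Conjecture 1.6]. This was known for rational homology spheres [6] and for manifolds with an isolated character [7]. Only our statements about skein modules depend on [5].

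The guiding idea is that unitary connections form an integration cycle for complex Chern–Simons theory, as in [8]. In finite dimensions such real cycles were studied by Barlet and Jeddi [9], and Jeddi proved Palamodov's nonvanishing conjecture for isolated real critical points. We prove nonvanishing for arbitrary critical loci and glue the local cycles together. A sheaf version of the Andreotti–Narasimhan theorem on Runge pairs [10] then shows that they survive globally. The signature bound combines Smith theory for sheaves (cf. [11]) with a real analog of Behrend's weighted Euler characteristic formula [12].

In section 2 we prove two general bounds for Lagrangian intersections with a real structure. We apply them to closed manifolds in section 3 and to knots in section 4.

## 2. Vanishing Cycles and Complex Conjugation

Let $(M,\omega)$ be a smooth complex symplectic variety of dimension $2n\ge4$. Let $L_0,L_1$ be smooth Lagrangian subvarieties, with square roots $K_i^{1/2}$ of their canonical bundles. Then $X=L_0\cap L_1$ carries a Verdier self-dual perverse sheaf $P$. We begin by recalling its construction from [13, Theorems 5.4 and 6.9] and [14].

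*Charts*

For a holomorphic function $f$ on an $n$-manifold, vanishing on its critical locus, put
$$\phi_f=R\Gamma_{\{\operatorname{Re}f\le0\}}(\mathbb Z)[n]\big|_{\operatorname{Crit}f}. \tag{2.1}$$
Its stalk cohomology is $H^{*+n}(B,B\cap\{\operatorname{Re}f>0\})$, where $B$ is a small ball. The Thom–Sebastiani isomorphism $\phi_f\boxtimes\phi_g\cong\phi_{f\boxplus g}$ is the cross product followed by enlargement of supports [15]. For $q=\sum z_j^2$ we have $\phi_q\cong\mathbb Z$, with a generator fixed by the oriented real sphere in the coordinates $z_j$.

A *polarization* is a local Lagrangian fibration $\pi$ transverse to both $L_i$. It identifies an open subset of $M$ with one in $T^*L_0$, with Liouville form $\lambda_\pi$. Then $L_1$ is the graph of $df_\pi$, where $f_\pi|_X=0$. Projection along the leaves identifies the canonical bundles of $L_0$ and $L_1$ over $X$. Let $Q_\pi$ be the double cover of square roots $K_0^{1/2}\to K_1^{1/2}$ of this identification. Locally,
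$$P\cong\phi_{f_\pi}\otimes_{\pm1}Q_\pi. \tag{2.2}$$

For transverse polarizations $\pi,\pi'$, define $h$ by $dh=\lambda_\pi-\lambda_{\pi'}+\pi'^*df_{\pi'}$ and $h|_X=0$. On the leaves of $\pi'$, this function has nondegenerate critical points along $L_0$, with values $f_{\pi'}$. On the leaves of $\pi$, it has nondegenerate critical points along $L_1$, with values $f_\pi$. The Morse lemma with parameters gives coordinates in which
$$f_\pi\boxplus q=h=f_{\pi'}\boxplus q'. \tag{2.3}$$
At a point of $X$, the nondegenerate forms $q,q'$ are the leafwise Hessians. They are determined continuously by the tangent spaces of $L_0$, $L_1$ and the two leaves.

The charts (2.2) are glued by the two Thom–Sebastiani isomorphisms for (2.3). Writing $q$ and $q'$ as sums of squares fixes generators of $\phi_q$ and $\phi_{q'}$. The associated volume forms $dz_1\cdots dz_n$ identify $Q_\pi$ with $Q_{\pi'}$, and the sign choices cancel.

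For a field $k$, the sheaf $P_k=P\otimes^Lk$ is again perverse and self-dual. For $k=\mathbb F$ the square roots play no role.

*Real Structures*

We make three assumptions.

* **(R1)** There is an antiholomorphic involution $c$ of $M$ which preserves each $L_i$ and satisfies $c^*\omega=\bar\omega$. We fix an open and closed subset $M^{\mathbb R}$ of its fixed locus, such that $Z=X\cap M^{\mathbb R}$ is compact.
* **(R2)** Each $L_i$ and each $L_i^{\mathbb R}=L_i\cap M^{\mathbb R}$ is nonempty, connected and simply connected. Also $w_2(M^{\mathbb R})=0$.
* **(R3)** $X$ is a closed subvariety of some $\mathbb C^N$, and $c$ acts on it by conjugating coordinates.

Since $L_i$ is simply connected, its square root is unique, so $c$ lifts antilinearly to $K_i^{1/2}$. The lift squares to $\pm1$, and looking at a fixed point shows that the sign is $+$. We choose a nowhere zero real section $e_i$ over $L_i^{\mathbb R}$, and orient $L_i^{\mathbb R}$ by $e_i^2$. Each component $C$ of $Z$ then has a local intersection number $I(C)$ of $L_0^{\mathbb R}$ with $L_1^{\mathbb R}$ in the symplectic manifold $M^{\mathbb R}$.

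*Under these assumptions we shall prove that, for every field $k$,*
$$\dim H^0(X,P_k)\ge b_0(Z), \tag{2.4}$$
*and that*
$$\dim H^*(X,P_{\mathbb F})\ge\sum_C|I(C)|. \tag{2.5}$$

Near any point of $Z$, real analytic Darboux coordinates provide $c$-invariant polarizations, which we call real. Any two are transverse to a third. For real polarizations the functions $f_\pi$ and $h$ are real. Hence (2.3) holds in real coordinates, with $q$ and $q'$ of the form $\sum\pm z_j^2$.

### 2.1. The Real Cycle

In this subsection coefficients are in $k$. We replace $\{\operatorname{Re}f\le0\}$ by $\{\operatorname{Im}f\le0\}$ in (2.1). Rotating the half-plane gives an isomorphism compatible with coordinate changes and with Thom–Sebastiani, so $P$ is unchanged.

Let $f$ be holomorphic on a ball $U\subset\mathbb C^n$ about $0$, and real on $U^{\mathbb R}=U\cap\mathbb R^n$. Since $U^{\mathbb R}\subset\{\operatorname{Im}f\le0\}$, the Thom class gives a morphism
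$$k_{U^{\mathbb R}}\cong R\Gamma_{U^{\mathbb R}}(k)[n]\longrightarrow \mathcal F:=R\Gamma_{\{\operatorname{Im}f\le0\}}(k)[n]. \tag{2.6}$$
Restricting to $X=\operatorname{Crit}f$, with $Z=X\cap\mathbb R^n$, we obtain the *real cycle*
$$\gamma_f\in\operatorname{Hom}(k_Z,\phi_f)=H^0_Z(X,\phi_f).$$

*Local Nonvanishing*

*If $0$ is a critical point of $f$, then $\gamma_f$ is nonzero on every neighborhood of $0$.*

Suppose otherwise. Shrink $U$ so that $\gamma_f=0$ and $U_+=U\cap\{\operatorname{Im}f\ge0\}$ is contractible. The latter is possible by the local conic structure of semianalytic sets.

The restriction $\mathcal F|_{U_+}$ is supported on $X$, because near a regular point with $\operatorname{Im}f=0$ the set $\{\operatorname{Im}f\le0\}$ is a half-space. Consequently the composite
$$k_{U^{\mathbb R}}\to\mathcal F|_{U_+}\to k_{U_+}[n]$$
factors through $\gamma_f$, and vanishes. This composite is the restriction of the Thom class to $H^n(U_+,U_+\setminus\mathbb R^n)$.

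The Thom class is the coboundary of the class $\mathrm{lk}\in H^{n-1}(\mathbb C^n\setminus\mathbb R^n)$ which measures linking with $\mathbb R^n$. Since $U_+$ is contractible, $\mathrm{lk}$ vanishes on $U_+\setminus\mathbb R^n$. Let $S\subset U$ be a sphere of small radius $r$ about $0$. By tautness of cohomology, $\mathrm{lk}$ vanishes on an open set $N$ with
$$(S\cap U_+)\setminus\mathbb R^n\ \subset\ N\ \subset\ S\setminus\mathbb R^n.$$
We now construct a cycle in $N$ with linking number $\pm1$.

Write $z=u+iv$. For $\delta>0$ set
$$g=f-i\delta\sum z_j^2,\qquad\text{so that}\qquad\operatorname{Im}g=\operatorname{Im}f-\delta(|u|^2-|v|^2).$$
Consider a point of $S$ with $\operatorname{Im}g\ge0$. If $|v|<|u|$, then $\operatorname{Im}f>0$, so the point lies in $N$. Otherwise it lies in the compact set
$$\{z\in S:\ |v|\ge|u|,\ \operatorname{Im}f\ge-\delta r^2\}.$$
As $\delta\to0$, these sets decrease to a subset of $N$. Therefore, for small $\delta$,
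$$\operatorname{Im}g<0\quad\text{on }S\setminus N. \tag{2.7}$$

Since $S\setminus N$ is compact, (2.7) persists when we replace $f$ by a Taylor polynomial of high degree in the definition of $g$. Now $g$ is a polynomial, and $\operatorname{Im}g=-\delta|u|^2$ on $\mathbb R^n$. Its critical point $0$ is nondegenerate, because the Hessian is a real symmetric matrix minus $2i\delta$ times the identity.

A polynomial is a locally trivial fibration outside finitely many values [16]. Choose an open ray from $0$ in the upper half-plane which avoids these values. Start with the local Lefschetz thimble of $0$ over this ray, and extend it by homotopy lifting until $|g|$ on its boundary exceeds $\max_{|z|\le r}|g|$.

The result is an $n$-disc $D$, mapped to $\mathbb C^n$, whose boundary lies outside $S$. We have $\operatorname{Im}g>0$ on $D$ except at its center, so $D$ meets $\mathbb R^n$ only there. The intersection is transverse, because the Hessian of $\operatorname{Im}g$ is positive definite on $T_0D$ and negative definite on $\mathbb R^n$.

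Perturb $D$ slightly, away from its center, to make it smooth and transverse to $S$. The boundary of the part of $D$ inside $S$ is then a cycle which links $\mathbb R^n$ once. By (2.7) it lies in $N$. This is a contradiction.

*Gluing*

We first check that $W\mapsto H^0_{Z\cap W}(W,P)$ is a sheaf on $X$. By perversity, $\mathcal H^{-j}(P)$ is supported on a complex analytic set of dimension at most $j$. Such a set meets the totally real manifold $M^{\mathbb R}$ in real dimension at most $j$. Hence $H^m_c(Z\cap W,P)=0$ for $m>0$. Duality gives $H^m_{Z\cap W}(W,P)=0$ for $m<0$ and all open $W$, which implies the sheaf property.

Thom classes multiply, so Thom–Sebastiani takes $\gamma_f\boxtimes\gamma_q$ to $\gamma_{f\boxplus q}$, with the product orientation. For $q=\pm z^2$ the real line crosses the thimble once, so $\gamma_q$ is the image of an integral generator. It follows from (2.3) that the local classes
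$$\gamma_{f_\pi}\otimes\beta,\qquad\beta\in Q_\pi,$$
agree up to sign on overlaps. In characteristic two they therefore glue. Otherwise the signs define a double cover $\widetilde Z\to Z$, and we must show that it is trivial.

Write $\beta(e_0)=b\,e_1$. Then $b^2$ is a real Jacobian of the projection along $\pi$, and $\beta$ is specified by the phase of $b$. Consider the sign relating two charts at $x\in Z$. By the gluing rule, it is computed from these phases, the orientations, and the leafwise Hessians in (2.3). So it depends only on linear data in $T_xM^{\mathbb R}$: the oriented Lagrangians $T_xL_i^{\mathbb R}$, the tangent spaces of the leaves, and the phases. It is locally constant in these data.

All such data are realized by linear Lagrangians and linear polarizations. The same signs therefore define a double cover of the space of pairs of oriented Lagrangian subspaces, and $\widetilde Z$ is induced from it.

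Now take a loop in $Z$. By (R2) it bounds discs $D_i$ in $L_i^{\mathbb R}$. Trivialize $TM^{\mathbb R}$ over $D_0$ so that $TL_0^{\mathbb R}$ is constant. Then $TL_1^{\mathbb R}$ describes a loop in the oriented Lagrangian Grassmannian, with class
$$\pm\langle c_1(M^{\mathbb R}),D_0\cup D_1\rangle\in\mathbb Z=\pi_1(U(n)/SO(n)).$$
This number is even because $w_2(M^{\mathbb R})=0$. Every double cover has trivial monodromy on an even class, so $\widetilde Z$ is trivial.

We thus obtain a class $\gamma_C\in H^0_C(X,P)$ for each component $C$ of $Z$. It is nonzero by local nonvanishing. Since $C$ is compact, Verdier duality gives
$$H^0(C,P|_C)\ne0. \tag{2.8}$$

*Extension to the Complex Locus*

*The restriction map $H^0(X,P)\to H^0(Z,P|_Z)$ is surjective.*

By (R3) we may regard $P$ as a perverse sheaf on $\mathbb C^N$, with $Z\subset\mathbb R^N$. A given class on $Z$ extends to an open neighborhood $W$. Choose a smooth function $\psi_0\ge0$ on $\mathbb R^N$ which vanishes on $Z$, is at least $2$ outside a compact subset of $W\cap\mathbb R^N$, and equals $|u|^2$ near infinity. Its Hessian is bounded. For large $R$, the function
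$$\psi(u+iv)=\psi_0(u)+R|v|^2$$
is therefore a strictly plurisubharmonic exhaustion, with $Z\subset\{\psi<1\}$ and $\{\psi\le1\}\subset W$. After a small perturbation it is also Morse for a complex Whitney stratification adapted to $P$, and $1$ is a regular value.

At a critical point on a stratum of complex dimension $d$, the tangential index is at most $d$. The normal Morse group of a perverse sheaf lies in degree $-d$ [17; 18, §10.3]. So the relative cohomology across a critical level vanishes in positive degrees, and a class of degree zero extends across that level.

Our class thus extends compatibly from $\{\psi\le1\}$ to all sublevel sets, and hence to $\mathbb C^N$. This proves surjectivity. Together with (2.8), it proves (2.4).

### 2.2. Involutions and Intersection Numbers

We return to the half-plane in (2.1).

*Smith Theory*

Suppose an analytic involution of $X$ lifts to an involution of $P_{\mathbb F}$. Perverse sheaves glue, so $P_{\mathbb F}$ descends to the Borel construction and has equivariant cohomology [19]. Let $A$ be $X$ or a compact invariant subanalytic subset. Then $H^*_{\mathbb Z/2}(A,P_{\mathbb F})$ is a finitely generated graded module over $H^*(B\mathbb Z/2;\mathbb F)=\mathbb F[w]$. Let $r(A)$ be its rank, which is its dimension in any large degree.

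The Gysin sequence gives $\dim H^*(A,P_{\mathbb F})=\dim\ker w+\dim\operatorname{coker}w$. Each free summand contributes one, and each cyclic torsion summand contributes two. Moreover, the free part of the action contributes nothing to equivariant cohomology in large degrees. Hence
$$\dim H^*(A,P_{\mathbb F})-r(A)\in2\mathbb Z_{\ge0},\qquad r(X)=r(X^{\rm fix}). \tag{2.9}$$

Conjugation lifts even to the integral sheaf $P$. Indeed, $c$ takes a polarization $\pi$ to a polarization $\bar\pi$ with $f_{\bar\pi}\circ c=\overline{f_\pi}$, so it preserves the supports in (2.1). Its lifts to $K_i^{1/2}$ take $Q_\pi$ to $Q_{\bar\pi}$. It takes Morse coordinates in (2.3) to conjugate Morse coordinates, which respects the oriented real spheres and conjugates the volume forms. These local maps therefore commute with gluing, and they define an involution of $P$.

Fix a component $C$ of $Z$. In large degrees, $H^j_{\mathbb Z/2}(C,P)$ is the Tate cohomology $\widehat H^j$ of $R\Gamma(C,P)$, which is 2-periodic and killed by $2$. The coefficient sequence gives
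$$r(C)=\dim\widehat H^0+\dim\widehat H^1.$$
The difference $\dim\widehat H^0-\dim\widehat H^1$ is the base-two logarithm of the Herbrand quotient. It is additive in exact triangles and vanishes on finite modules. On $\mathbb Z$ with $c=\pm1$ it equals $\pm1$. Thus it is the graded trace of $c$ on $H^*(C,P_{\mathbb Q})$.

Since $c$ fixes $C$ pointwise, this trace is the integral of the stalkwise trace with respect to Euler characteristic. In a real chart at $x$, let $s(x)=\pm1$ according as the projection $L_1^{\mathbb R}\to L_0^{\mathbb R}$ preserves or reverses orientation. Then $c$ acts on $Q_\pi$ by $b\mapsto\bar b=s(x)b$. By the Lefschetz formula for an involution, the stalkwise trace is $(-1)^n\nu(x)$, where
$$\nu(x)=s(x)\big(1-\chi(B^{\mathbb R}\cap\{f_\pi>0\})\big)$$
and $B^{\mathbb R}$ is a small real ball about $x$. We conclude that
$$r(C)\ge\Big|\int_C\nu\,d\chi\Big|. \tag{2.10}$$

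*The Index Formula*

In view of (2.9) and (2.10), the bound (2.5) follows from
$$I(C)=\pm\int_C\nu\,d\chi. \tag{2.11}$$

We use Kashiwara's index theorem in the following form [18, §§9.5, 9.7]. Let $\Lambda$ be a conic subanalytic Lagrangian cycle in the cotangent bundle of an oriented analytic manifold, lying over a compact set. Its local intersection number at $(x,0)$ with the graph of $d(\frac12|y-x|^2)$ is a constructible function of $x$. The Euler integral of this function is the intersection number of $\Lambda$ with the zero section.

Deform $M^{\mathbb R}$ to the normal bundle $T^*L_0^{\mathbb R}$ of $L_0^{\mathbb R}$, with parameter $t$. In a real chart, $L_1^{\mathbb R}$ becomes the graph of $df/t$ for $t>0$, oriented by $s$. The boundary of this semianalytic family at $t=0$ is a conic subanalytic cycle $\Lambda$ lying over $Z$. It is Lagrangian, since limits of multiples of $df$ are conormal to the strata of a Thom $a_f$ stratification [20].

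For $0\le t\le1$, the closure of the family meets the zero section in the compact set $Z\times[0,1]$. So the part of $\Lambda$ over $C$ has intersection number $\pm I(C)$ with the zero section.

It remains to compute the local number at a point $x$, which we take as the origin. Up to a universal sign, it is $s(x)$ times the degree of the vector field $ty-\nabla f$ on a small sphere $S$. Here $t>0$ is small compared with the radius.

The tangential part of this field is $-\nabla(f|_S)$. It vanishes at the points where $\nabla f=ay$ for some real $a$. At such points $f$ and $a$ have the same sign. This follows from the curve selection lemma, since $df=a\,d(|y|^2/2)$ along any curve of such points issuing from $0$.

The function $f|_S$ has finitely many critical values. So its critical points with $f>0$ form a compact set, and $a>t$ on this set once $t$ is small. The field then has no zeros on $S$, and it is an inward normal exactly at these points. Morse's boundary version of the Poincaré–Hopf formula gives, for small $\epsilon>0$,
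$$\deg(ty-\nabla f)=1-\chi(S\cap\{f\ge\epsilon\})=1-\chi(B^{\mathbb R}\cap\{f>0\}).$$
(Degree formulas of this type are classical; see [21].) The local number is therefore $\nu(x)$, up to the universal sign. This proves (2.11), and with it (2.5).

### 2.3. Moduli Spaces of Flat Connections

Each theory in Table 1 is $H^*(X,P)$ for the Lagrangians of a Heegaard splitting $U_0\cup_\Sigma U_1$. It is independent of the splitting [2, 3], and we take the genus to be $g\ge6$.

For $HP(Y)$, the space $M$ consists of the irreducible characters of $\Sigma$. For $HP_\tau(K)$, the knot meets each handlebody in one boundary-parallel arc. Then $M$ consists of the irreducible characters of the twice-punctured surface with trace $\tau$ at the punctures.

For $HP_\#(Y)$, the space $M$ consists of the conjugacy classes of solutions to $\prod_{j=1}^{g+1}[A_j,B_j]=-1$. On $L_i$, the extra pair of matrices can be fixed to be the quaternions $\mathbf i,\mathbf j$, so that $L_i\cong SL(2,\mathbb C)^g$.

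In all cases $\omega$ is defined by the trace form. We let $c$ be induced by $A\mapsto(A^\dagger)^{-1}$, and take $M^{\mathbb R}$ to be the $SU(2)$ locus. Then $c$ conjugates $\omega$ and all traces, and preserves each $L_i$.

Let us check (R2). In the framed case $L_i^{\mathbb R}=SU(2)^g$. In the other two cases, start with $SU(2)^g$ or $S^2\times SU(2)^g$, remove the reducible locus, and divide by the free action of $SO(3)$. The reducible locus has real codimension $2g-2$ or $2g$, so the result $L_i^{\mathbb R}$ is connected and simply connected. The same argument, with the same real codimensions, applies to $L_i$.

Next, $M^{\mathbb R}$ is a free $SO(3)$ quotient of the regular part of a level set of a map
$$SU(2)^{2m}\times(S^2)^p\to SU(2),\qquad p\in\{0,2\}.$$
If $E$ is the associated oriented rank three bundle, then
$$TM^{\mathbb R}\oplus E^{\oplus2}\oplus\mathbb R^p\cong E^{\oplus(2m+p)}.$$
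Thus $w_2(M^{\mathbb R})=(2m+p-2)\,w_2(E)=0$.

It remains to check (R3) and the compactness of $Z$, which we do case by case.

## 3. Unitary Connections and Homologies of 3-Manifolds

In quaternionic coordinates, $SL(2,\mathbb C)$ is the quadric $\sum z_j^2=1$ in $\mathbb C^4$, and its real locus is $SU(2)$. So $X=\mathrm{Hom}(\pi_1Y,SL(2,\mathbb C))$ satisfies (R3), with compact real locus, for every $Y$. The bound (2.4) with $k=\mathbb Q$ is (1.6).

*Homology Spheres*

Let $Y$ be an integral homology sphere. Its only reducible character is the trivial one, which is isolated because $H^1(Y;\mathbb C^3)=0$. Trace functions therefore embed the irreducible characters as a closed subvariety of some $\mathbb C^N$, and $Z(Y)$ is compact.

By Casson's definition, $\sum_CI(C)=\pm2\lambda(Y)$ [22]. So (2.5) gives the first part of (1.7).

Clearly $HP^*(S^3)=0$. If $Y\ne S^3$, geometrization provides a prime summand $Y'\neq S^3$ which is Seifert fibered, toroidal or hyperbolic. In the first two cases $\pi_1Y'$ has an irreducible $SU(2)$ representation [23]. Then so does $\pi_1Y$, and (2.4) applies.

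In the hyperbolic case, write $Y=Y'\#Y''$. Lift the holonomy of $Y'$ to $SL(2,\mathbb C)$ and extend it trivially over $Y''$, obtaining $\rho$. Weil rigidity gives $H^1(Y';\operatorname{Ad}\rho)=0$, and Mayer–Vietoris then gives $H^1(Y;\operatorname{Ad}\rho)=0$. So $\rho$ is a transverse intersection point, and it contributes a summand $\mathbb Z$ to $HP^0(Y)$. This completes the proof of (1.7).

*Skein Modules*

Put $A=-e^{\hbar/2}$, complete the skein module $\hbar$-adically, and then invert $\hbar$. By [5, Theorem B], the result is isomorphic to $HP^0_\#(Y;\mathbb C)((\hbar))$. By [24, Proposition 4.10], it is a quotient of $\mathcal S(Y)\otimes_{\mathbb Q(A)}\mathbb C((\hbar))$. Hence (1.6) gives, *for every closed connected oriented 3-manifold,*
$$\dim_{\mathbb Q(A)}\mathcal S(Y)\ \ge\ b_0\big(\mathrm{Hom}(\pi_1Y,SU(2))\big)\ \ge\ 1. \tag{3.1}$$

Moreover, *every rational homology sphere other than $S^3$ has $\dim\mathcal S(Y)\ge2$.* Indeed, the trivial representation is isolated, so by (3.1) any nontrivial $SU(2)$ representation suffices. If there is none, then $H_1(Y)=0$, and the argument above gives an isolated irreducible character. We then use [7, Theorem 1.5]: for a rational homology sphere, $\dim\mathcal S(Y)$ is at least the number of central characters plus the number of isolated noncentral ones.

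This settles the rational homology sphere case of the problem from Kirby's list stated as Conjecture 1.3 in [7]. That paper proves it for hyperbolic manifolds, and for rational homology spheres with $H_1(Y;\mathbb F)\ne0$.

## 4. Unitary Connections and Knot Homologies

Let $K\subset S^3$, with $\tau=2\cos\alpha$ and $\Delta_K(e^{2i\alpha})\neq0$. There is exactly one reducible character with meridian trace $\tau$, represented by an abelian representation $\rho$.

The condition on $\Delta_K$ says that the off-diagonal part of $H^1(S^3\setminus K;\operatorname{Ad}\rho)$ vanishes. The space of cocycles then has dimension three, which is the dimension of the smooth family of abelian representations through $\rho$. So all nearby representations are abelian, and the reducible character is isolated among those of trace $\tau$.

As in section 3, it follows that (R3) holds and that $Z_\tau(K)$ is compact. Now (2.4) gives (1.2).

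*The Equivariant Signature*

Present $K$ as a closed braid on $m\ge7$ strands. The boundary of the braid box divides $S^3$ into balls $B_0$ and $B_1$, each containing $m$ trivial arcs. Let $M'$ be the space of irreducible $SU(2)$ characters of this $2m$-punctured sphere, with all meridian traces $\tau$. Let $L'_i\subset M'$ consist of those which extend over $B_i\setminus K$. Heusener and Kroll, extending work of Lin, proved under our assumption on $\Delta_K$ that [25]
$$L_0'\cdot L_1'=\pm\tfrac12\sigma_K(e^{2i\alpha}). \tag{4.1}$$
We need to compare this with the numbers $I(C)$.

Transfer tubular neighborhoods of $m-1$ of the arcs in $B_1$ to $B_0$. This gives a Heegaard splitting $U_0\cup U_1$ of genus $m-1$, in which $K$ meets each handlebody in one boundary-parallel arc. For $U_0$, the required disc is the union of the bridge discs in $B_0$ and strips in the tubes.

Work near $Z$. Let $V\subset M^{\mathbb R}$ be the locus where the meridians of all the tubes have trace $\tau$. The group $\pi_1(U_1\setminus K)$ is freely generated by these meridians and that of the remaining arc. So the $m-1$ traces define a submersion on $L_1^{\mathbb R}$. In particular, $V$ is smooth, cooriented and transverse to $L_1^{\mathbb R}$.

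Restriction to the punctured sphere is a torus bundle $V\to M'$, with one circle of gluing parameters for each tube. Under this map, $L_0^{\mathbb R}$ is the full preimage of $L_0'$, while $L_1^{\mathbb R}\cap V$ maps diffeomorphically to $L_1'$.

We can therefore compute $I(C)$ first in $V$ and then in $M'$. Up to sign, it is the contribution of $C$ to (4.1). Thus
$$\sum_C|I(C)|\ge\tfrac12|\sigma_K(e^{2i\alpha})|,$$
and (2.5) gives (1.3).

*Traceless Holonomy*

At $\tau=0$ there is a second involution. Let $\eta$ be the character of the knot group which sends meridians to $-1$, and put $\iota(\rho)=\rho\otimes\eta$. This is a holomorphic symplectic involution of $M$ preserving both Lagrangians. It therefore lifts to $P_{\mathbb F}$.

Its fixed points on $X$ are the binary dihedral characters, whose number is well known [26]. To recall the count, a matrix which conjugates $\rho$ to $\rho\otimes\eta$ anticommutes with all meridians. Diagonalizing it makes the meridians antidiagonal. The Wirtinger relations then say that their upper entries form a Fox coloring with values in $\mathbb C^*$. Up to scale there are $\det K$ such colorings. Discarding the constant one and dividing by inversion leaves $\frac12(\det K-1)$ fixed points.

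At a fixed point $x$, the action of $\iota$ on cocycles is conjugation by $\operatorname{diag}(i,-i)$. The invariant part of $T_xX\subset H^1(S^3\setminus K;\operatorname{Ad}\rho)$ thus lies in $H^1(S^3\setminus K;\mathbb C_\eta)$. This group vanishes, since $\Delta_K(-1)\ne0$. So
$$(T_xX)^\iota=0. \tag{4.2}$$

By the equivariant Darboux theorem there is an $\iota$-invariant polarization at $x$: choose a common Lagrangian complement to the $T_xL_i$ in each eigenspace. The function $f_\pi$ is then invariant, and the kernel of its Hessian is $T_xX$. By (4.2), its restriction to the fixed submanifold is nondegenerate.

The fixed part of the Milnor fiber is therefore empty or homotopy equivalent to a sphere. So the Milnor fiber has even Euler characteristic, and the stalk of $P_{\mathbb F}$ at $x$ has odd total dimension. By (2.9), the number $r(\{x\})$ is odd. Summing over the fixed points and using (2.9) again, we find
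$$\dim HP^*_0(K;\mathbb F)-\tfrac12(\det K-1)\in2\mathbb Z_{\ge0}.$$
Murasugi's congruence $\det K\equiv(-1)^{\sigma(K)/2}\pmod4$ [27] now gives (1.4).

*Examples*

**Unknot.** For the unknot $X$ is empty, so the homology vanishes. Kronheimer and Mrowka proved that every nontrivial knot group has an irreducible $SU(2)$ representation with traceless meridian [28]. By (1.2), the group $HP^0_0(K)$ then has positive rank. This proves (1.5). It covers knots with trivial Alexander polynomial, for which the bounds in (1.3) and (1.4) are zero.

**Two-Bridge Knots.** The group is generated by two meridians $a,b$. At $\tau=0$, the scheme $X$ is embedded in $\mathbb C$ by the function $\operatorname{tr}(ab)$, which is $\iota$-invariant. So $\iota$ acts trivially on $X$, and (4.2) shows that $X$ consists of $\frac12(\det K-1)$ reduced points. All of them are unitary. Thus (1.2) at $\tau=0$ and the inequality in (1.4) are equalities for every two-bridge knot.

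**$(2,k)$ Torus Knots.** Here $\det K=k$ and $|\sigma(K)|=k-1$, so (1.3) is also an equality at $\tau=0$. This agrees with the count in [1]. Conversely, *these knots and their mirrors are the only nontrivial alternating knots with $\dim HP^*_0(K;\mathbb F)=\frac12|\sigma(K)|$.*

To see this, take a reduced alternating diagram with $\kappa$ crossings and $\ell\ge2$ Seifert circles. The Bankwitz–Crowell inequality says that $\kappa\le\det K$ [29]. If the equality holds, then (1.4) gives
$$\det K-1\le|\sigma(K)|\le\kappa-\ell+1\le\kappa-1\le\det K-1.$$
Hence $\ell=2$, and the diagram is a closed two-strand braid.

Finally, we note two limits of the method. It proves (1.3) only with coefficients in $\mathbb F$. It also gives unknot detection only at $\tau=0$, since for other traces one would need the corresponding existence theorem for $SU(2)$ representations.
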